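\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem*{prop*}{Proposition \thesubsection}
\newtheorem*{thm*}{Theorem \thesubsection}
\newtheorem*{lem*}{Lemma \thesubsection}

\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bU}{\mathbb U}
\newcommand{\bW}{\mathbb W}
\newcommand{\bK}{\mathbb K}
\newcommand{\bM}{\mathbb M}
\newcommand{\bL}{\mathbb L}
\newcommand{\bV}{\mathbb V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CS}{\mathit{CS}}
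\newcommand{\pa}{\partial}
\newcommand{\pab}{\bar\partial}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}

\begin{document}
\title[Global CR invariants]{Global CR Invariants and the Hirachi Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{primary: 32V05, 53A55; secondary: 17B56, 32T15, 58A20}
\keywords{CR structure, global invariant, $Q'$--curvature, pseudo--Einstein
structure, tractor connection, Gelfand--Fuks cohomology}

\begin{abstract}
We classify the integral invariants of strictly pseudoconvex CR manifolds of
dimension $2n+1$ that are built from the curvature and torsion of a contact
form. If the integral is independent of the contact form, we prove that the
integrand is the sum of a local CR invariant and a divergence. This is the CR
counterpart of Alexakis' theorem on global conformal invariants. We then treat
integrals that are only independent of the choice of a pseudo--Einstein contact
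form, which are the subject of Hirachi's conjecture. Modulo local invariants
and divergences, their integrands form a space whose dimension is the number of
partitions of $n$. A basis is given by the $Q'$--curvature and Marugame's
characteristic densities. Thus the known counterexamples to the conjecture
account for all of its failure.
\end{abstract}

\maketitle

\section{Introduction}\label{1}
Fefferman proposed in \cite{F1,F2} to study the invariants of a strictly
pseudoconvex hypersurface through an ambient metric and the conformal structure
that it induces on a circle bundle. For local scalar invariants this programme
was carried out in \cite{BEG,H1}, and \v Cap and Gover \cite{CG} showed how the
natural bundles on the two spaces are related by tractor calculus. There is a
second classification problem, which concerns integrals of curvature. In
conformal geometry Deser and Schwimmer conjectured that an integrand with
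conformally invariant integral is made up of a local conformal invariant, a
divergence and the Pfaffian. This was proved by Alexakis \cite{Al}. A K\"ahler
version is due to Alexakis and Hirachi \cite{AH}.

The CR problem cannot be reduced to Alexakis' theorem, since Fefferman spaces
are very special conformal manifolds. It also has a new feature. The best known
global CR invariants, those of Burns and Epstein \cite{BE,M1} and the total
$Q'$--curvature \cite{CY,H2}, are \emph{secondary}: they must be computed with
a pseudo--Einstein contact form. Hirachi conjectured in \cite{H3} that the
integrand of any secondary invariant is the sum of a multiple of $Q'$, a local
CR invariant and a divergence. Case and Gover \cite{CaGo} then found a further
integrand in dimension five, and counterexamples to the conjecture were given by
Reiter and Son \cite{RS} and by Case and Takeuchi \cite{CT}. Marugame \cite{M3}
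attached a secondary invariant $\int I_\Phi$ to each invariant polynomial $\Phi$
of degree at most $n$; see \cite{Ma} for a related construction. As far as we
know, it has remained open whether this list is complete.

We prove that it is. Theorem \ref{4.4} states that in dimension $2n+1$ the
integrand of any secondary invariant has the form
$$
c\,Q'+I_{\Phi_2}+\dots+I_{\Phi_n}+(\text{local CR invariant})+(\text{divergence}).
$$
Here $\Phi_d$ is a polynomial of degree $d$ in the traces of the second and
higher powers of the curvature, and $c$ and the $\Phi_d$ are uniquely
determined. Theorem \ref{4.2} states that only the last two terms occur if the
integral is independent of the choice among all contact forms. On the way we
find all variational problems for real hypersurfaces in $\C^{n+1}$ whose
Euler--Lagrange expression is biholomorphically invariant.

The proof does not manipulate complete contractions. The leading term of an
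invariant at the hyperquadric is a multilinear functional, which we interpret in
the relative Lie algebra cohomology of $\fsl_{n+2}$. A resolution by formal
holomorphic vector fields shows that a class of middle degree is determined by
its functional. In the relevant range of weights the module of curvature jets is
self--dual, and Poincar\'e duality turns this uniqueness statement into the
existence of a pointwise invariant integrand. The remaining obstructions lie in
Gelfand--Fuks cohomology, and we match them with the $I_\Phi$ by an explicit
transgression. Descent arguments of the kind we use come from local BRST
cohomology \cite{BBH} and the variational bicomplex \cite{An}. They were applied
to global conformal invariants in \cite{BFL}.

Section \ref{2} describes the invariants and their leading terms. The linearised
problem is solved in section \ref{3}, and the non--linear results are deduced in
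section \ref{4}.

\section{Global invariants and their leading terms}\label{2}

\subsection{Natural densities}\label{2.1}
All CR manifolds are integrable, strictly pseudoconvex and of dimension $2n+1$,
with $n\geq1$. We put $N=n+1$. A differential form attached to a positive
contact form $\theta$ is \emph{natural} if it is given by a universal polynomial
formula in the Webster--Tanaka curvature, torsion and their covariant
derivatives, and is unchanged when $\theta$ is multiplied by a constant.
Coefficients may be complex. We give weight $1$ to a derivative along the
contact distribution, and weight $2$ to the Reeb derivative, the curvature and
the torsion. A \emph{natural density} is a natural $(2n+1)$--form, so it is
$\theta\wedge(d\theta)^n$ times a scalar invariant of weight $2n+2$. It is a
\emph{divergence} if it is the exterior derivative of a natural $2n$--form, and
a \emph{local invariant} if it does not depend on $\theta$.

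A contact form is \emph{pseudo--Einstein} if it is locally volume normalised
with respect to a closed section of the canonical bundle \cite{Lee,CY}. On a
hypersurface $M\subset\C^N$ we write $\theta_M$ for the form normalised by
$dz^1\wedge\dots\wedge dz^N$. We call a natural density \emph{primary} if its
integral over every compact CR manifold is independent of $\theta$. We call it
\emph{secondary} if this holds as $\theta$ ranges over the pseudo--Einstein
forms. Identities involving secondary densities are asserted for
pseudo--Einstein forms only.

Two standard facts will be used freely. First, every finite jet of a CR
structure occurs on the boundary of a bounded strictly pseudoconvex domain in
$\C^N$, and every finite jet of a pseudo--Einstein structure occurs as a jet of
some $(M,\theta_M)$ of this kind. Secondly, the natural forms are exactly the
invariantly defined forms that depend polynomially on the Taylor coefficients of
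a normal form. This follows by passing to exponential coordinates and applying
Weyl's invariant theory for $U(n)$.

\subsection{Characteristic densities}\label{2.2}
Let $\rho$ be a Fefferman defining function of $M\subset\C^N$, so $\rho$ solves
the Monge--Amp\`ere equation modulo $\rho^{n+2}$ and is unique modulo
$\rho^{n+3}$, see \cite{F1}. In homogeneous coordinates $Z^I$ put
$r=|Z^0|^2\rho$. The ambient metric $h=(\pa_I\pa_{\bar J}r)$ is homogeneous of
degree zero. Hence $A=h^{-1}\pa h$ is a connection on a trivial bundle of rank
$N+1$ near $M$. It transforms as a connection under biholomorphisms, and along
$M$ it is the ambient version of the standard tractor connection. Let $\Omega$
be its curvature.

We write $\Inv^d$ for the invariant polynomials of degree $d$ on $\fsl_{N+1}$,
and apply them to trace--free parts. For $d\leq N$ a basis is formed by the
products of traces $\tr(\Omega^j)$, $j\geq2$, of total degree $d$. For
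$\Phi\in\Inv^d$ with $2\leq d\leq n$ define
$$
I_\Phi=\Res\big(i\,\pa\log\rho\wedge\pab\log\rho\wedge
(i\pab\pa\log\rho)^{n-d}\wedge\Phi(\Omega)\big).
$$
Here a collar of $M$ is identified with $M\times(-\epsilon,\epsilon)$ by the
normalised gradient flow of $\rho$ for the K\"ahler metric with potential
$-\log\rho$, and $\Res$ is the coefficient of $d\rho/\rho$ in the Laurent
expansion. The ambiguity of $\rho$ has weight $2n+4$ and does not enter. So
$I_\Phi$ is a natural density for pseudo--Einstein forms.

The form $\Omega$ is the renormalised curvature used by Marugame, and the main
theorem of \cite{M3} says that \emph{$I_\Phi$ is secondary}. The
$Q'$--curvature, viewed as a density, is also secondary, and its integral over
the sphere is nonzero \cite{CY,H2,M2}. Up to a constant its integral is
Marugame's invariant for $\Phi=1$.

For $\Phi\in\Inv^N$ let $\CS_\Phi$ be the restriction to $M$ of the
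Chern--Simons form $T\Phi(A)$. This uses the coordinates of $\C^N$ and is not
natural in general.

\subsection{The linearised curvature}\label{2.3}
Let $\Sigma=G/P$, with $G=SU(N,1)$, be the sphere in $\C P^N$. We identify the
complement of a point with the hyperquadric $\rho_0=0$, where
$\rho_0=\operatorname{Im}w-|z|^2$. The complexified Lie algebra of $G$ is
$\fg=\fsl_{N+1}=\fg_-\oplus\fg_0\oplus\fp_+$. Here
$\fg_-=\fg_{-2}\oplus\fg_{-1}$ is the Heisenberg algebra, and
$\fg_{-1}=\fa^+\oplus\fa^-$ is the sum of the two abelian subalgebras defining
the CR structure. We put $\fp=\fg_0\oplus\fp_+$.

Nearby hypersurfaces are given by $\rho_0+f=0$, with
$f=f(z,\bar z,\operatorname{Re}w)$. To first order $f$ is a density of weight
$(1,1)$. Let $\bU$ be the $\fg$--module of formal densities $f$ at the origin,
and let $\bW^+$ and $\bW^-$ be the formal holomorphic and antiholomorphic vector
fields. Taking the normal component of a vector field gives an exact sequence of
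$\fg$--modules
\begin{equation}\label{CM}
0\to\fg\to\bW^+\oplus\bW^-\to\bU\to\bK\to0,
\end{equation}
in which $\bK$ is the space of Chern--Moser normal forms \cite{CM}. Stars will
denote restricted duals, spanned by Taylor coefficients. A coefficient of $f$ of
weighted degree $m$ has weight $m-2$. Then $\bU^*$ is a generalised Verma
module, on which $\fg_-$ acts by total derivatives. The weights of $\bK^*$ are
at least $2$. For $n\geq2$ its part of weight $2$ is irreducible and consists of
the components of the Chern--Moser tensor. We put
$$
\bM_d=S^d\bK^*,
$$
and let $\cS_d\subset\bM_d$ be the space of $P$--invariant scalars of weight
$2n+2$. These are the local invariants of the linearised theory.

The linearisation of $r$ is an extension $\tilde f$ of $f$ which is homogeneous
of bidegree $(1,1)$ and harmonic modulo $r^{n+2}$. Let $H$ be the trace--free
part of $(\pa_I\pa^J\tilde f)$, a $\fg$--valued function near $\Sigma$. The
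linearisations of $A$ and $\Omega$ are $\pa H$ and
$$
\ka=\pab\pa H.
$$
If $f$ comes from a field in $\bW^+$, lift that field to a divergence--free
homogeneous field $v^J$. Then we may take $\tilde f=v^J\bar Z_J$, so that
$H=\pa_Iv^J$ is holomorphic and $\ka=0$. The conjugate statement holds for
$\bW^-$. The jets of $\tilde f$ form a $\fg$--module that agrees with $\bU$ in
weights below $2n+4$. The ambiguity of $\tilde f$ will therefore not affect any
expression used below.

\subsection{Leading terms}\label{2.4}
By a \emph{Lagrangian} we mean a form of top degree on hypersurfaces in $\C^N$
that depends real analytically on a finite jet. A natural density gives a
Lagrangian by using $\theta_M$. We call a Lagrangian \emph{invariant} if its
Euler--Lagrange expression is invariant under the flows of polynomial
holomorphic vector fields.

The space $S^d\bU^*/\fg_-S^d\bU^*$ consists of the translation invariant
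densities of degree $d$ in $f$, modulo total derivatives. We identify its
elements with the \emph{functionals} that they define on compactly supported
$f$. Let $\cF_d$ be the space of those functionals whose Euler--Lagrange
expression $\cE(f)$ is $\fg$--equivariant and depends only on the image of the
jet of $f$ in $\bK$. Each element of $\cS_d$ defines a functional in $\cF_d$.

\begin{lem*}
(1) Secondary densities and the $\CS_\Phi$ are invariant Lagrangians.

\noindent
(2) If an invariant Lagrangian has nonzero Euler--Lagrange expression, then the
first nonzero term of positive degree in the Taylor expansion of its integral in
$f$ lies in $\cF_d$ for some $d\geq2$.

\noindent
(3) For $d\geq2$, each $s\in\cS_d$ is the part of lowest degree of a local
invariant.
\end{lem*}
\begin{proof}
(1) Let $M$ bound a domain and let $\psi$ be biholomorphic near the closure of
this domain. Then $\psi^*\theta_{\psi(M)}$ is pseudo--Einstein, so a secondary
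density has the same integral over $M$ and $\psi(M)$. Varying $M$ gives the
claim.

Let $\cJ$ be the space of infinite jets of pointed hypersurfaces. The formula
$\sum_j h^{-1}(\pa h/\pa z^j)\,dz^j$ defines a connection on $\cJ$, again
denoted $A$, which is equivariant under biholomorphisms. So for $\Phi\in\Inv^N$
the closed form
\begin{equation}\label{chi}
\chi_\Phi=\Phi(dA+A\wedge A)=d\,T\Phi(A)
\end{equation}
on $\cJ$ is invariant. The Euler--Lagrange expression of $\CS_\Phi$ is obtained
by integrating by parts the component of $\chi_\Phi$ of vertical degree one, and
is therefore invariant too.

(2) The Euler--Lagrange expression vanishes at $f=0$ by dilation invariance, and
by analyticity it has a first nonzero Taylor term $\cE$. A holomorphic vector
field changes $f$ by its image under \eqref{CM}, plus terms of positive degree
in $f$. Hence $\cE$ factors through $\bK$. For fields in $\fg$ the image is
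zero, and the next term shows that $\cE$ is equivariant.

(3) By \cite{BEG}, see also \cite{H1}, every $P$--invariant polynomial in the
jets of the linearised ambient curvature is a linear combination of complete
contractions. In weight $2n+2$ the same contractions of the covariant
derivatives of the full ambient curvature are independent of the ambiguity of
$\rho$, so they are local invariants.
\end{proof}

For $\Phi\in\Inv^d$, $2\leq d\leq N$, let $\ell_\Phi\in\cF_d$ be the term of
degree $d$ of $\int I_\Phi$, or of $\int\CS_\Phi$ if $d=N$. There are no terms
of lower degree, since $A$ vanishes at $f=0$.

\section{Invariant functionals on the homogeneous model}\label{3}

\subsection{Cochains as differential forms}\label{3.1}
For a $\fg$--module $\bV$, or a complex of such modules, we abbreviate the
relative cochains $C^k(\fg,\fg_0;\bV)$ and their cohomology to $C^k(\bV)$ and
$H^k(\bV)$. The space $G/G_0$ is the manifold $\cP$ of pairs $(x,y)$ of distinct
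points of $\Sigma$. Thus $C^k(S^d\bU^*)$ consists of the $G$--invariant
$k$--forms on $\cP$ that are polynomial of degree $d$ in the jet of $f$ at $x$,
and the differential is the exterior derivative. Restricting a cochain to
$\fg_-$ means restricting the form to a \emph{slice} $y=\mathrm{const}$, which
is a copy of the Heisenberg group. In degree $2n+1$ this restriction defines the
functional of the cochain. Since $\La^{2n+1}\fg_-$ has weight $2n+2$, a cochain
takes its values in weights at most $2n+2$. The elements of $\cS_d$ are the
cocycles in $C^{2n+1}(\bM_d)$ that are pulled back by $(x,y)\mapsto x$.

Let $Z$ vary in a collar of $\Sigma$ and let $Y$ be a null vector representing
$y$. The function $\log(|\langle Z,Z\rangle|/|\langle Z,Y\rangle|^2)$ is
$\log|\rho_0|$, up to a constant, in Heisenberg coordinates with $y$ at
infinity. Let $u$ and $v$ be its $\pa$ and $\pab$ derivatives with respect to
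$Z$ alone. Then
\begin{equation}\label{uv}
du=\om-a,\qquad dv=b-\om,
\end{equation}
where $\om=\pab_Z\pa_Z\log|\langle Z,Z\rangle|$ and
$$
a=d_y\pa_Z\log\langle Z,Y\rangle,\qquad b=-d_y\pab_Z\log\langle Y,Z\rangle.
$$
These three $2$--forms are closed and invariant. The forms $a$ and $b$ are
smooth across $\Sigma$, and vanish on slices. On $\cP$ the forms $a$ and $-b$
are, up to a common sign, curvatures of the density bundles of weights $(1,0)$
and $(0,1)$.

The algebra $H^*(\C)$ is the cohomology of the variety of incident points and
hyperplanes in $\C P^N$, and up to a common factor $a$ and $-b$ are its two
hyperplane classes. Write $h_j$ for the complete symmetric polynomial of degree
$j$. Then $H^*(\C)$ is generated by $a$ and $b$. There is no relation of
polynomial degree at most $n$, and the only relation of degree $n+1$ is
$h_{n+1}(a,b)=0$. In top degree $a^{n+1}b^n=-a^nb^{n+1}\neq0$, while all other
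monomials vanish.

\subsection{A resolution}\label{3.2}
Dualising \eqref{CM} gives a resolution of $\bK^*$. Its $d$th graded symmetric
power is a resolution $R_d$ of $\bM_d$, with terms
$$
S^i\bU^*\otimes\La^j(\bW^+)^*\otimes\La^k(\bW^-)^*\otimes S^l\fg^*,
\qquad i+j+k+l=d,
$$
placed in degree $j+k+2l$. The terms with $i=0$ and $jk=0$ form a subcomplex
$X_d$. We put $Y_d=R_d/X_d$.

\begin{lem*}
Let $d\geq1$. Then $H^k(Y_d)=0$ for $k\leq2n$, and a class in $H^{2n+1}(Y_d)$
is determined by the functional of its component in $S^d\bU^*$. For $d\geq2$
every element of $\cF_d$ arises in this way.
\end{lem*}
\begin{proof}
The module $\bU^*$ is free over $U(\fg_-)$. As $\fg_-$--modules, the
$(\bW^\pm)^*$ are induced from the two subalgebras $\fa^\pm$. These intersect
trivially, so by the Poincar\'e--Birkhoff--Witt theorem each of the two modules
is free over the other subalgebra. Hence $(\bW^+)^*\otimes(\bW^-)^*$ is free
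over $U(\fg_-)$. The tensor product of a free module with any module is free.
So each term $\bV$ of $Y_d$ is a direct summand of a free module, and
$H^k(\fg_-,E\otimes\bV)=0$ for $k\leq2n$ and any $E$. The Hochschild--Serre
spectral sequence of $\fg_-\oplus\fg_0\subset\fg$ now shows that $H^k(\bV)=0$
for $k\leq2n$, and that $H^{2n+1}(\bV)$ injects into $\bV/\fg_-\bV$. It follows
that $H^k(Y_d)=0$ for $k\leq 2n$, and that
$$
H^{2n+1}(Y_d)=\ker\big(H^{2n+1}(Y_d^0)\to H^{2n+1}(Y_d^1)\big),
\qquad Y_d^0=S^d\bU^*.
$$

An element of $\cF_d$ is the integral of $\frac1df\,\cE(f)$. This density is
pointwise invariant, so it is a cocycle with values in $Y_d^0$. Its image in
$Y_d^1$ is a multiple of $c\,\cE(f)$, where $c$ is the image in $\bU$ of a
variable element of $\bW^+\oplus\bW^-$. The linearisation $\cE'(f)$ is formally
self--adjoint, and $\cE'(f)f=(d-1)\cE(f)$. Modulo total derivatives,
$c\,\cE(f)$ is therefore a multiple of $f\,\cE'(f)c=0$. By the injectivity just
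proved, its class in $H^{2n+1}(Y_d^1)$ vanishes.
\end{proof}

\subsection{Gelfand--Fuks cohomology}\label{3.3}
Write $\bW^+=\prod_{j\geq-1}W_j$, where the fields in $W_j$ have coefficients of
degree $j+1$, so that $W_0=\fgl_N$. We have $W_1=W_1'\oplus W_1''$, with $W_1''$
the divergence--free fields, and $\fg=W_{-1}\oplus W_0\oplus W_1'$. Let $R$ be
the $\fgl_N$--valued $2$--form given by the bracket $W_{-1}\times W_1\to W_0$.
We use the following result of Gelfand and Fuks \cite[section 2.2]{Fu}: the
$\fgl_N$--invariants in $\La(\bW^+/W_0)^*$ form the polynomial algebra on
$\tr R,\dots,\tr R^N$, truncated above form degree $2N$.

\begin{prop*}
For $d\geq1$ and $k\leq2N$, the inclusion of $S^d\fg^*$ into $X_d$ in degree
$2d$ induces an isomorphism
$$
\Inv^d\otimes H^{k-2d}(\C)\cong H^k(X_d).
$$
\end{prop*}
\begin{proof}
The left hand side is $H^{k-2d}(S^d\fg^*)$. The complex $X_d$ is the sum of two
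subcomplexes $X^+$ and $X^-$, involving $\bW^+$ and $\bW^-$ respectively, which
intersect in $S^d\fg^*$. It suffices to show that $H^k(X^\pm/S^d\fg^*)=0$ for
$k\leq2N$. By symmetry we consider $X^+$. The spectral sequence of
$\fg_0\subset\fgl_N\subset\fg$ reduces the claim to the same vanishing for
cohomology relative to $\fgl_N$.

Now $X^+$ is a Koszul complex, quasi--isomorphic to $\La^d(\bW^+/\fg)^*$ placed
in degree $d$. The cochains of $(\fg,\fgl_N)$ with values in this module are the
invariants in $\La(\bW^+/W_0)^*$ that have exactly $d$ arguments in $\bW^+/\fg$.
They all have even total degree, so the differential is zero.

Split $R=R'+R''$ according to $W_1=W_1'\oplus W_1''$. For suitable dual bases
$e^i$ of $W_{-1}^*$ and $e_j$ of $(W_1')^*$ we have
$R'^i{}_j=e^i\wedge e_j+t\delta^i_j$ with $t=e^k\wedge e_k$, while $\tr R''=0$
and $R''^i{}_j\wedge e^j=0$. So each $\tr R^m$ is a polynomial in $t$ and the
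traces of powers of $R''$. Restriction to $\fsl_N$ is an isomorphism on
$\Inv^d$ for $d\leq N$. Counting dimensions, we see that the cohomology of $X^+$
is the direct sum of the spaces
$$
\{t^j\Phi(R''):\Phi\in\Inv^d\}\cong\Inv^d,\qquad j+d\leq N.
$$

The cohomology of $S^d\fg^*$ is $\Inv^d\otimes\C[t]/(t^{N+1})$. The extension
$0\to(\bW^+/\fg)^*\to(\bW^+)^*\to\fg^*\to0$ is represented by the
$\fg$--component of the bracket of $\fg$ with its graded complement. The part of
this cocycle with arguments in $W_{-1}$ and $W_1$ is $\pm R''$, and only such
arguments occur in invariant forms. Hence $t^j\Phi$ is mapped to
$\pm t^j\Phi(R'')$. This map is bijective in degrees at most $2N$, and its
source vanishes in degree $2N+1$, which proves the claim.
\end{proof}

Together with Lemma \ref{3.2} this gives $H^k(\bM_d)\cong H^k(X_d)$ for
$k\leq2n$, and an exact sequence
\begin{equation}\label{main}
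0\to H^{2n+1}(\bM_d)\to H^{2n+1}(Y_d)\overset{\delta}{\longrightarrow}
\Inv^d\otimes H^{2(N-d)}(\C)\to H^{2n+2}(\bM_d).
\end{equation}
In particular, \emph{a class in $H^{2n+1}(\bM_d)$ is determined by its
functional}. For $d\geq2$ we regard $\cF_d$ as a subspace of $H^{2n+1}(Y_d)$.

\subsection{The characteristic functionals}\label{3.4}
The restriction of $\ka$ to $\Sigma$ is a cocycle in $C^2(\bK^*\otimes\fg)$, so
each $\Phi\in\Inv^d$ gives a cocycle $\Phi(\ka)\in C^{2d}(\bM_d)$.

\begin{prop*}
Let $2\leq d\leq N$. The last map in \eqref{main} sends $\Phi\otimes p$ to
$\pm\Phi(\ka)\wedge p$, and there is a constant $c\neq0$ such that
$$
\delta\ell_\Phi=c\,\Phi\otimes h_{N-d}(a,b)\qquad\text{for all }\Phi\in\Inv^d.
$$
\end{prop*}
\begin{proof}
By \ref{2.3}, the differential of $R_1$ maps $H$ to a sum $c^++c^-$, where $c^+$
is holomorphic with values in $(\bW^+)^*\otimes\fg$, and $c^-$ is
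antiholomorphic with values in $(\bW^-)^*\otimes\fg$. It maps $c^+$ to the
identity $e\in\fg^*\otimes\fg$. Let $D$ be the total differential of
$C^*(R_1\otimes\fg)$. Then
$$
D(\pa H+c^+)=\ka-\pa(c^++c^-)+\pa c^++e=\ka+e.
$$
Polarising $\Phi$, we obtain
\begin{equation}\label{link}
DT=\Phi(\ka)-\Phi(-e),\qquad
T=\sum_{i=0}^{d-1}\Phi\big(\pa H+c^+,\ka^i,(-e)^{d-1-i}\big).
\end{equation}
This proves the first claim. If $d=N$, then $\Phi(\ka)$ is the pullback of a
$2N$--form on $\Sigma$, and vanishes. So $T$ is a cocycle modulo $X_d$. Its
component in $S^d\bU^*$ is $\Phi(\pa H,\ka^n)$, which is a nonzero multiple of
the leading term of $\CS_\Phi$. This settles the case $d=N$.

Now let $k=n-d\geq0$. Each $y$ determines Heisenberg coordinates up to an affine
automorphism. These give a $G$--equivariant retraction of the space of pairs
$(Z,y)$ onto $\cP$, and a canonical Euler field $\rho_0\,\pa/\pa\rho_0$ along
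its fibres. For a form with a pole along $\cP$, let $\Res$ be the contraction of
this field with the part of the Laurent expansion that is homogeneous of degree
zero. Then $\Res$ is equivariant and anticommutes with $d$. Moreover
$\Res((u+v)\wedge\alpha)=\alpha|_\cP$ for smooth $\alpha$. Put
$$
\beta=\Res\big(u\wedge v\wedge h_k(\om,a,b)\wedge\Phi(\ka)\big)\in C^{2n+1}(\bM_d).
$$
Since $a$ and $b$ vanish on slices, the functional of $\beta$ is a nonzero
multiple of $\ell_\Phi$. Using \eqref{uv} and the identity
$(\om-a)h_k(\om,a,b)=h_{k+1}(\om,b)-h_{k+1}(a,b)$, and likewise with $a$ and $b$
exchanged, we find
$$
d\big(u\,v\,h_k(\om,a,b)\big)=u\,h_{k+1}(\om,a)+v\,h_{k+1}(\om,b)-(u+v)\,h_{k+1}(a,b).
$$
Each of $u$, $\om$ and $a$ contains one holomorphic differential in $Z$, and
$\Phi(\ka)$ contains $d$ of them. As $k+2+d>N$, the product of the first term
with $\Phi(\ka)$ is zero. The same holds for the second term, by counting
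antiholomorphic differentials. Hence
$$
d\beta=h_{k+1}(a,b)\wedge\Phi(\ka).
$$
By \eqref{link}, the cochain $\beta-h_{k+1}(a,b)\wedge T$ has differential
$h_{k+1}(a,b)\wedge\Phi(-e)$, which has values in $X_d$. It has the same
functional as $\beta$, so the result follows.
\end{proof}

\subsection{Self--duality}\label{3.5}
We first show that $\bK^*$ may be replaced by a simple module.

\begin{lem*}
Let $n\geq2$. In weights below $2n$, the module $\bK^*$ agrees with the simple
highest weight module $\bL$ generated by the Chern--Moser tensor.
\end{lem*}
\begin{proof}
We write highest weights as $(N+1)$--tuples, shifted by $(n+1,n,\dots,0)$. That
of $\bU^*$ is $(n+2,n,n-1,\dots,1,-1)$, and that of any composition factor is a
permutation of it. Decomposing polynomials in $z$ and $\bar z$ into harmonics
shows that the $\fg_0$--types in $\bU^*$ have the form
$$
(\lambda,\ n+p,\ n-1,\dots,2,\ 1-q,\ \mu),\qquad p,q\geq0,
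$$
and that such a type has weight $n+1-\lambda+\mu$. It is a permutation of the
above only if $p,q\in\{0,2\}$. The weight is then $-2$ or $2n+4$ if $p=q=0$, it
is $0$ or $2n+2$ if $p\neq q$, and it is $2$ or $2n$ if $p=q=2$. The weights of
$\bK^*$ are at least $2$, and its part of weight $2$ is irreducible. So $\bK^*$
has one composition factor $\bL$, and all the others lie in weights at least
$2n$. If $\bK_1^*$ is the submodule generated in weight $2$, then
$\bK_1^*\to\bK^*$ and $\bK_1^*\to\bL$ are isomorphisms in weights below $2n$.
\end{proof}

\begin{prop*}
Let $3\leq d\leq N$.

\noindent
(1) The space $H^{2n+1}(\bM_d)$ is spanned by the classes of elements of $\cS_d$.

\noindent
(2) The kernel of the last map in \eqref{main} is $\Inv^d\otimes h_{N-d}(a,b)$.
\end{prop*}
\begin{proof}
In a monomial of degree $d\geq3$ and weight at most $2n+2$, each factor has
weight at most $2n-2$. By the lemma, $C^*(\bM_d)=C^*(\bV)$ with $\bV=S^d\bL$.
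Let $\tau$ be a Chevalley involution of $\fg$. It preserves $\fg_0$ and
exchanges $\fg_-$ and $\fp_+$. Since $\bL$ is simple, its contravariant form is
non--degenerate, and identifies $\bL^*$ with the twist of $\bL$ by $\tau$. So
$\tau$ induces an isomorphism $C^*(\bV)\cong C^*(\bV^*)$.

(1) These complexes are finite dimensional, and $\fg/\fg_0$ has dimension
$4n+2$. Poincar\'e duality gives a perfect pairing of $H^{2n+1}(\bV)$ with
$H^{2n+1}(\bV^*)$. An element of $\cS_d$ is supported on $\La^{2n+1}\fg_-$, so
its pairing with a cocycle $\gamma$ involves only the value of $\gamma$ on
$\La^{2n+1}\fp_+$. The annihilator of the $\fp_+$--invariant vectors in $\bV$ is
$\fp_+\bV^*$. Thus $\gamma$ annihilates $\cS_d$ if and only if this value lies
in $\fp_+\bV^*$. Applying $\tau$, we obtain a class in $H^{2n+1}(\bV)$ whose
value on $\La^{2n+1}\fg_-$ lies in $\fg_-\bV$, so that its functional is zero.
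By \eqref{main} this class vanishes. Hence $\cS_d$ has zero annihilator.

(2) The kernel contains the stated space by Proposition \ref{3.4}. For $d=N$
there is nothing more to prove, so let $3\leq d\leq n$. The cocycle $\ka$ only
involves weights at most $5<2n$, so it defines a class in $H^2(\bL\otimes\fg)$.
Let $\ka^\tau\in H^2(\bL^*\otimes\fg)$ be its transform. Contracting $\bL$ with
$\bL^*$ gives a class in $H^4(\fg\otimes\fg)=H^4(\C)\otimes(\fg\otimes\fg)^\fg$.
This is the Casimir tensor times some $\gamma\in H^4(\C)$. We claim that
$\gamma$ is a nonzero multiple of $ab$.

The form $\ka$ has type $(1,1)$, so it vanishes on $\La^2\fa^\pm$. Hence
$\gamma$ restricts to zero on the fibres $\C P^n$ of both projections of the
incidence variety, and the coefficients of $a^2$ and $b^2$ vanish. Let
$\xi_1,\xi_2\in\fg_{-1}$ be root vectors for the negatives of the first and last
simple roots $\alpha_1,\alpha_N$. They generate, with their opposites, a
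subalgebra $\fsl_2\oplus\fsl_2$. The restriction of $\gamma$ to the
corresponding $\C P^1\times\C P^1$ is a nonzero multiple of $B(m,m)$, where
$m=\ka(\xi_1,\xi_2)$ and $B$ is the contravariant form on $\bL\otimes\fg$.

The vector $m$ is nonzero, since $\xi_1\wedge\xi_2$ generates the primitive part
of $\fa^+\otimes\fa^-$ and $\ka$ contains the Chern--Moser tensor. As $\ka$ is a
$P$--equivariant map on $\La^2(\fg/\fp)$, the vector $m$ is annihilated by all
positive root spaces. Its weight $-\alpha_1-\alpha_N$ has trivial infinitesimal
character. The summand of $\bL\otimes\fg$ with this character is the translate
of $\bL$ between two regular blocks, so it is simple \cite[section 7.8]{Hu}. It
is orthogonal to the other summands, so $B$ is non--degenerate on it. Hence
$B(m,m)\neq0$, which proves the claim.

It follows that the contraction of $\Phi(\ka)$ with $\Phi'(\ka^\tau)$ is a
nonzero multiple of $\langle\Phi,\Phi'\rangle(ab)^d$. Here
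$\langle\ ,\ \rangle$ is induced by the Killing form and is non--degenerate on
$\Inv^d$. Suppose that $\sum\Phi_i\otimes p_i$ is in the kernel, with linearly
independent $\Phi_i$. Pairing with the classes $\Phi'(\ka^\tau)\wedge p'$ gives
$(ab)^dp_ip'=0$ for all polynomials $p'$ of degree $n-d$. By the top degree
relations in \ref{3.1}, this says that consecutive coefficients of $p_i$ are
equal. So $p_i$ is a multiple of $h_{N-d}(a,b)$.
\end{proof}

\subsection{The linearised classification}\label{3.6}

\begin{thm*}
For $2\leq d\leq N$, every $\ell\in\cF_d$ is the sum of the functional of an
element of $\cS_d$ and of $\ell_\Phi$, for a unique $\Phi\in\Inv^d$. We have
$\delta\ell=c\,\Phi\otimes h_{N-d}(a,b)$. For $d>N$ we have $\cF_d=0$.
\end{thm*}
\begin{proof}
The map $\delta$ kills the functionals of $\cS_d$, and $h_{N-d}(a,b)\neq0$ in
$H^*(\C)$ for $2\leq d\leq N$. So Proposition \ref{3.4} gives the formula for
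$\delta\ell$ and the uniqueness of $\Phi$. For $3\leq d\leq N$ the decomposition
follows from \eqref{main} and Proposition \ref{3.5}. For $d=2$ the
Euler--Lagrange expression is an invariant linear operator between two fixed
density bundles. Such an operator is unique up to a factor \cite{Lep}, so
$\cF_2$ is spanned by $\ell_\Phi$ with $\Phi=\tr\Omega^2$. For $d>N$ the weights
of $\bM_d$ exceed $2n+2$, so both neighbours of $H^{2n+1}(Y_d)$ in \eqref{main}
vanish.
\end{proof}

\section{Decomposition of global invariants}\label{4}

\subsection{Invariant variational problems}\label{4.1}

\begin{thm*}
Every invariant Lagrangian has the same Euler--Lagrange expression as
$$
W+I_{\Phi_2}+\dots+I_{\Phi_n}+\CS_\Psi,
$$
for some local invariant $W$, some $\Phi_d\in\Inv^d$ and some $\Psi\in\Inv^N$.
\end{thm*}
\begin{proof}
If the Euler--Lagrange expression is nonzero, consider the leading term in
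$\cF_d$ from Lemma \ref{2.4}. By Theorem \ref{3.6} and part (3) of that lemma,
we can remove it by subtracting a local invariant and either $I_\Phi$ or
$\CS_\Phi$. This raises $d$, and $\cF_d=0$ for $d>N$.
\end{proof}

\subsection{Primary invariants}\label{4.2}

\begin{thm*}
Every primary density is the sum of a local invariant and a divergence. If its
Euler--Lagrange expression is nonzero, then the leading term of its integral is
the functional of an element of some $\cS_d$.
\end{thm*}
\begin{proof}
Natural forms are polynomials in the Chern--Moser coefficients and in the jet of
$\theta$ in normal coordinates. We use the freedom in the normalisation to fix
the $1$--jet of $\theta$, which reduces $P$ to $U(n)$, and we filter by the
degree $e$ in the Chern--Moser coefficients. The graded pieces are described as
follows. Let $\cB^{p,q}$ be the $G$--invariant part of the variational bicomplex
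of contact forms on $\Sigma$, with values in $\bM_e$. We take only forms that
are polynomial in the higher jets of $\theta$ and unchanged under constant
rescaling. Then the graded piece of the natural $p$--forms is $\cB^{p,0}$. The
exterior derivative induces the horizontal differential $d_H$, and the variation
of $\theta$ induces the vertical differential $d_V$.

For $q\geq1$ the rows $\cB^{*,q}$ are exact in degrees $p\leq2n$. Indeed, after
filtering by the degree in the higher jets of $\theta$, the operator $d_H$
becomes the cochain differential of $\fg_-$. Its coefficients have as a tensor
factor the $q$th exterior power of the dual jets of a free function. So they
form a direct summand of a free module, as in Lemma \ref{3.2}.

Each $1$--jet of a contact form at $x$ extends to a unique Heisenberg contact
form, with pole at some $y\neq x$. This makes the jet space an equivariant
vector bundle over the space of triples consisting of $x$, $y$ and a Heisenberg
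form with pole $y$. The latter is an $\mathbb R_+$--bundle over $\cP$. It has an
invariant connection form $\vartheta$ that vanishes along the Heisenberg forms,
and we normalise it by $d\vartheta=a-b$. By the fibrewise Poincar\'e lemma,
restriction is a quasi--isomorphism from the total complex of $\cB$ to
$C^*(\bM_e)\oplus\vartheta\wedge C^*(\bM_e)$.

Now let $L$ be primary, with lowest part $L_e\in\cB^{2n+1,0}$, so $e\leq N$. The
variation of $L$ under $\theta\mapsto(1+\Upsilon)\theta$ can be integrated by
parts to $\Upsilon$ times a natural density. That density vanishes because $L$
is primary. Hence $d_VL_e$ is $d_H$--exact, and by exactness of the rows $L_e$
extends to a closed form of total degree $2n+1$. Its restriction is
$\alpha+\vartheta\wedge\beta$, where
$$
d\beta=0,\qquad d\alpha=-(a-b)\wedge\beta.
$$
The functional $\ell$ of $\alpha$ is the term of degree $e$ of $\int L$. It
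vanishes for $e\leq1$ for reasons of weight, and lies in $\cF_e$ otherwise.

We claim that $\beta$ is exact and that $\ell$ is the functional of some
$s\in\cS_e$. Suppose that $e\geq2$. By \ref{3.3}, $\beta=\beta_0+D\eta$ in
$C^*(R_e)$, with $\beta_0\in\Inv^e\otimes\C[a,b]$. Then
$\alpha+(a-b)\wedge\eta$ is a cocycle modulo $X_e$ with functional $\ell$, so
Theorem \ref{3.6} gives
$$
-(a-b)\beta_0=\delta\ell=c\,\Phi\otimes h_{N-e}(a,b).
$$
There are no relations between $a$ and $b$ in this degree. Putting $a=b$ gives
$\Phi=0$, and then $\beta_0=0$. This proves the claim for $e\geq2$. For $e=1$ we
have $H^{2n}(\bM_1)=0$, since $\Inv^1=0$. For $e=0$, the class of $\beta$ is a
polynomial whose product with $a-b$ is a multiple of $h_{n+1}(a,b)$, so it is
zero by the same argument. Whenever $\ell=0$ we take $s=0$.

After a change by a coboundary we may assume that $\beta=0$. Then $\alpha-s$ is
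a cocycle with zero functional. It is exact by \eqref{main}, or because
$H^{2n+1}(\C)=0$ if $e=0$. So $L_e-s=d_HK$ for some $K\in\cB^{2n,0}$. Lift $K$
to a natural form, and lift $s$ to a local invariant by Lemma \ref{2.4}.
Subtracting both contributions from $L$ gives a primary density with larger $e$,
and induction proves the first statement. As long as $\ell=0$ we subtract only
divergences, which proves the second.
\end{proof}

\subsection{Natural forms on the space of hypersurfaces}\label{4.3}
For secondary densities the variations of $\theta$ are pluriharmonic, and the
rows used above need not be exact. We vary the hypersurface instead. Let
$\Gamma$ be the pseudogroup of biholomorphisms with constant Jacobian. Its
complexified formal Lie algebra is $\fs=\fs^+\oplus\fs^-$, where
$\fs^\pm\subset\bW^\pm$ are the fields of constant divergence.

The kernel of $\fs\to\bU$ is $\fg_-\oplus\fg_0$, and the image contains all
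terms of weighted degree at most $2$. Choose a real, $G_0$--invariant graded
complement $\bK'$ to the image. Normalising one degree at a time, as in
\cite{CM}, shows that every element of $\cJ$ is $\Gamma$--equivalent to a graph
with $f\in\bK'$, uniquely up to $G_0$. Let $\cN^{p,q}$ be the
$\Gamma$--invariant forms in the variational bicomplex of $\cJ$ that depend
polynomially on the coefficients $\varphi$ of this normal form. Then $\cN^{p,0}$
consists of the natural $p$--forms of pseudo--Einstein structures, and
$$
\cN=\big(S(\bK')^*\otimes\La(\fg_-\oplus\bU)^*\big)^{G_0}.
$$
This is finite dimensional in each degree, since the $\varphi$ have positive
weight.

\begin{lem*}
(1) For $q\geq1$ the rows $\cN^{*,q}$ are exact in degrees $p\leq2n$.

\noindent
(2) In degrees at most $2N$, the Chern--Weil map of the $G_0$--structure
identifies the total cohomology of $\cN$ with the invariant polynomials on
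$\fsl_n\subset\fg_0$. In particular $H^{2n+1}(\cN)=0$.
\end{lem*}
\begin{proof}
(1) Filter by the degree in $\varphi$. Then $d_H$ becomes the cochain
differential of $\fg_-$ with coefficients in $S(\bK')^*\otimes\La^q\bU^*$, which
is a direct summand of a free module.

(2) Restriction to the $\Gamma$--orbit of the hyperquadric maps $\cN$ onto
$C^*(\fs,\fg_0;\C)$. The kernel is generated by the $\varphi$ and their
covariant differentials $\nabla\varphi$, taken with respect to an invariant
$G_0$--connection. Filter it by the total number of such factors, and then by
the number of factors $\nabla\varphi$. What remains of the differential is the
Koszul differential $\varphi\mapsto\nabla\varphi$. So the kernel is acyclic.

By the case $j=0$ of the computation in \ref{3.3}, the complex
$C^*(\fs^\pm,\fgl_N;\C)$ has zero differential, and is the polynomial algebra on
Chern forms $c_2^\pm,\dots,c_N^\pm$, truncated above degree $2N$. Here
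$c_1^\pm=0$. We apply Cartan's model \cite{GHV} to
$\fg_0\subset\fgl_N\oplus\fgl_N$. It computes $H^*(\fs,\fg_0;\C)$ from
$$
C^*(\fs^+,\fgl_N;\C)\otimes C^*(\fs^-,\fgl_N;\C)\otimes(S\fg_0^*)^{\fg_0}
\otimes\La(\eta_1^\pm,\dots,\eta_N^\pm),
$$
with $d\eta_i^\pm=c_i^\pm-c_i^\pm|_{\fg_0}$. The truncation begins in degree
$2N+2$, so it does not affect the cohomology in degrees at most $2N$. For
$i\geq2$ the generator $\eta_i^\pm$ eliminates $c_i^\pm$. The two generators
$\eta_1^\pm$ eliminate the two independent characters $c_1^\pm|_{\fg_0}$, whose
common kernel is $\fsl_n$.
\end{proof}

\begin{prop*}
(1) A natural density whose Euler--Lagrange expression vanishes is a divergence
for pseudo--Einstein forms.

\noindent
(2) Let $\Psi\in\Inv^N$. If $\CS_\Psi$ has the same Euler--Lagrange expression
as a natural density, then $\Psi$ is a multiple of the Chern polynomial $c_N$.
\end{prop*}
\begin{proof}
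Integration by parts with the Webster--Tanaka connection writes any element of
$\cN^{2n+1,1}$ as $f\,\cE$ plus $d_H$ of an element of $\cN^{2n,1}$.

(1) If $L$ has zero Euler--Lagrange expression, then $d_VL$ is $d_H$--exact in
$\cN$. By part (1) of the lemma, $L$ extends to a closed form of total degree
$2n+1$. This form is exact by part (2), and its component of type $(2n+1,0)$
gives $L=d_HK$.

(2) Let $L$ be the natural density. The form $\chi_\Psi$ from \eqref{chi} lies
in $\cN$, and the component of type $(2n+1,1)$ of $\chi_\Psi-dL$ is
$d_H$--exact. Removing the components one at a time, by part (1) of the lemma,
shows that $\chi_\Psi$ is exact. On the other hand, $\chi_\Psi$ is a
characteristic form of an invariant connection on the bundle associated to the
$\fg_0$--module $\C^{N+1}$. By part (2) its class is $\Psi|_{\fsl_n}$. Now
$\Psi$ is a polynomial in $c_2,\dots,c_N$, of which $c_2,\dots,c_n$ are
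algebraically independent on $\fsl_n$. So $\Psi$ is a multiple of $c_N$.
\end{proof}

\subsection{Secondary invariants}\label{4.4}

\begin{thm*}
In dimension $2n+1$, a natural density is secondary if and only if, for
pseudo--Einstein contact forms, it equals
$$
c\,Q'+I_{\Phi_2}+\dots+I_{\Phi_n}+W+dK,
$$
where $c$ is a constant, $\Phi_d\in\Inv^d$, $W$ is a local invariant and $K$ is
a natural $2n$--form. The constant $c$ and the polynomials $\Phi_d$ are uniquely
determined. Modulo local invariants and divergences, the secondary densities
form a space whose dimension is the number of partitions of $n$.
\end{thm*}
\begin{proof}
Densities of this form are secondary by \ref{2.2}. Conversely, let $L$ be
secondary and apply Theorem \ref{4.1}. Then $\CS_\Psi$ has the same
Euler--Lagrange expression as the natural density $L-W-\sum I_{\Phi_d}$. By
Proposition \ref{4.3}, $\Psi$ is a multiple of $c_N$, and if $\Psi=0$ then this
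density is a divergence.

Local invariants and the $I_{\Phi_d}$ vanish identically on the sphere, while
$Q'$ has nonzero integral there. So for $L=Q'$ we must have $\Psi\neq0$. For
general $L$ we can therefore arrange $\Psi=0$ by subtracting a multiple of $Q'$.
This gives the decomposition.

Suppose that a density of the stated form is zero. Integrating over the sphere
gives $c=0$. If some $\Phi_d$ is nonzero, take the least such $d$. Then the
leading term of $\int W$ is $-\ell_{\Phi_d}$. But $W$ is primary, so by Theorem
\ref{4.2} its leading term is the functional of an element of $\cS_d$. This
contradicts the uniqueness in Theorem \ref{3.6}.

Finally, $\dim\Inv^d$ is the number of partitions of $d$ with no part equal to
$1$. Adjoining $n-d$ parts equal to $1$ shows that
$1+\sum_{d=2}^n\dim\Inv^d$ is the number of partitions of $n$.
\end{proof}

\subsection*{Remarks}
(1) The quotient in Theorem \ref{4.4} has dimension $1,2,3,5,7$ for manifolds of
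dimension $3,5,7,9,11$. Hirachi's original conjecture is the statement that it
has dimension one, and so holds exactly for $n=1$.

\noindent
(2) On a spherical CR manifold $W$ and the $I_{\Phi_d}$ vanish. Hence every
secondary invariant restricts to a universal multiple of the total
$Q'$--curvature on compact spherical pseudo--Einstein manifolds.

\noindent
(3) The hypothesis on $L$ was used only for boundaries of domains in $\C^{n+1}$.
Invariance of the integral in that class therefore implies invariance on all
compact pseudo--Einstein manifolds.

\noindent
(4) The terms $W$ and $dK$ are not separately unique, since a local invariant
can be a divergence; see \cite{CaGo,CT} for examples.

\end{document}
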